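\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\m{\mathfrak m}
\def\p{\mathfrak p}
\def\q{\mathfrak q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Valuation rings and completions of infinite directed unions\\ of local monoidal transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a quasi-excellent local domain of dimension $d$ whose residue field has finite $p$-degree $\rho$, and let $V$ be a valuation ring birationally dominating $R$. We prove that $V$ extends to a valuation ring of a rational function field in $d+\rho+3$ variables that is the union of a sequence of regular local rings, each a local monoidal transform of the one before. If $R$ is regular, the sequence starts at a localized polynomial ring over $R$. Thus the theorems of Abhyankar and Shannon hold in every dimension and every characteristic, including mixed characteristic, once indeterminates are adjoined. Over a perfect field, we also determine the completions of directed unions of monoidal transforms along a normal crossings element, and the homomorphic images of such directed unions.
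\end{abstract}

\noindent{\it Keywords:} regular local ring, local monoidal transform, valuation ring, local uniformization, Shannon extension.

\noindent{\it 2020 MSC:} 13H05, 13A18, 14E15.

\section{Introduction}

Let $(R,\m)$ be a regular local ring of dimension $d\ge 2$. Let $P$ be a prime ideal of height at least $2$ with $R/P$ regular, and let $y\in P\setminus\m^2$. A localization of $R[P/y]$ at a prime lying over $\m$ is a regular local ring, called a {\it local monoidal transform} of $R$ with center $P$. It is a {\it local quadratic transform} if $P=\m$. Following \cite{HLOST} and \cite{Gue}, the union of an infinite sequence of such transforms is called a quadratic or monoidal {\it Shannon extension} of $R$. This article concerns two questions: which valuation rings are Shannon extensions, and what other rings occur?

For $d=2$, Abhyankar \cite[Lemma 12]{Abh} proves that quadratic transforms reach every valuation ring birationally dominating $R$. Shannon \cite{Sha} shows that this fails for $d\ge3$. He also proves that monoidal transforms suffice if $R$ is excellent and either has residue characteristic zero or is equicharacteristic of dimension at most $3$. Whether they suffice for every excellent $R$ is a form of the embedded local uniformization problem.

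Cossart and Piltant \cite{CP} prove resolution of singularities in dimension three in all characteristics. For varieties over a perfect field of characteristic $p$, resolution has recently been announced for large $p$ by Perry and Schreieder \cite{PS}, who also report an anonymous formal proof for all $p$. We make no use of these announcements. The other results known to us for arbitrary valuations in arbitrary dimension and positive residue characteristic require a finite extension of the quotient field. They are due to de Jong \cite{dJ}, Knaf and Kuhlmann \cite{KK}, Temkin \cite{Tem} and, for all quasi-excellent rings, Gabber \cite{ILO}. They do not produce the regular ring by a sequence of monoidal transforms.

We show that a purely transcendental extension can replace the finite one, and that monoidal transforms then suffice. Let $R$ be any quasi-excellent local domain of dimension $d$, with quotient field $F$ and residue field of finite $p$-degree $\rho$. (For a perfect residue field, $\rho=0$.) Let $V$ be a valuation ring birationally dominating $R$, and put $N=d+\rho+3$. We prove in Theorem~\ref{main} that there is a valuation ring $V^*$ of $F(t_1,\dots,t_N)$ such that
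$$V^*\cap F=V\qquad\text{and}\qquad V^*=\bigcup_{i\ge0}R_i,$$
where each $R_i$ is a regular local ring and $R_{i+1}$ is a local monoidal transform of $R_i$ with center of height $2$. If $R$ is regular, then $R_0$ is a localization of $R[t_1,\dots,t_N]$. There is no restriction on the characteristic or on the rank of $V$. The theorem does not settle the original problem, which asks for $N=0$.

As to the second question, Heinzer, Loper, Olberding, Schoutens and Toeniskoetter \cite{HLOST} prove that a quadratic Shannon extension has the form $T\cap V$, with $T$ a regular Noetherian domain and $V$ a valuation ring. They also show that its maximal ideal is principal or idempotent. Guerrieri \cite{Gue} poses the problem of understanding the monoidal Shannon extensions that are neither quadratic nor valuation rings, and he describes several families. Granja \cite{Gra} characterizes the monoidal sequences whose union is a valuation ring.

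In Theorem~\ref{completion} we consider an arbitrary sequence of local homomorphisms of smooth germs of dimension at most $s$ over a perfect field, together with an element $x$ having normal crossings in each germ. We prove that the $x$-adic completion of the limit is also the completion of a monoidal Shannon extension of a localized polynomial ring in $2s+1$ variables. In Corollary~\ref{images} we deduce that the homomorphic images of monoidal Shannon extensions are exactly the limits of germs of bounded embedding dimension. The extensions we construct have an intersection decomposition like that of \cite{HLOST}, but Example~\ref{wild} shows that their ideal theory can be very different.

Both theorems rest on one construction. Suppose that a regular local ring $A$ is a quotient $S/(z_1,\dots,z_n)$ of a regular local ring $S$. Monoidal transforms make the $z_i$ divisible by a high power $x^l$, and modulo $x^l$ the new ring is a localized polynomial ring over $A$. The new variables can then be used to present the next ring of a tower. Hence a fixed number of variables serves for an infinite tower. For Theorem~\ref{main}, the tower comes from Gabber's theorem.

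Dividing an ideal by an element in this way is N\'eron's dilatation \cite[Section 3.2]{BLR}. Nested unions of localized polynomial rings with a given completion are studied by Heinzer, Rotthaus and Wiegand; see for example \cite{HRW}. The idea of obtaining a valuation on a rational function field from successive algebraic approximations is also classical; see Kuhlmann \cite{Kuh}.

We use the terminology of \cite{Mat}, and local rings are not assumed to be Noetherian. The maximal ideal of a local ring $A$ is $\m_A$. The {\it $p$-degree} of a field $k$ of characteristic $p>0$ is $\log_p[k:k^p]$; we take it to be $0$ in characteristic zero.

\section{Monoidal transforms along a regular quotient}

\begin{definition}
Let $S$ be a regular local ring. A {\it partial system} is a list of elements that is part of a regular system of parameters. A {\it monomial} is an element $uy_1^{e_1}\cdots y_r^{e_r}$, where $u$ is a unit, $y_1,\dots,y_r$ is a partial system, and $r$ and the $e_i$ are positive. It is {\it transversal} to a partial system $z$ if $z,y_1,\dots,y_r$ is a partial system. An {\it elementary transform} of $S$ is a local monoidal transform whose center has height $2$.
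\end{definition}

For a list $z=(z_1,\dots,z_n)$ we write $z/\varepsilon$ for the list of the $z_i/\varepsilon$. The letter $U$ denotes a list of indeterminates of the same length.

\begin{lemma}\label{dilate}
Let $z$ be a nonempty partial system of a regular local ring $S$, and let $\varepsilon$ be a monomial transversal to $z$. Then $S[z/\varepsilon]\cong S[U]/(z-\varepsilon U)$. Every localization of this ring at a prime $Q$ lying over $\m_S$ is obtained from $S$ by finitely many elementary transforms.
\end{lemma}

\begin{proof}
The presentation is the standard one, since $\varepsilon,z_1,\dots,z_n$ is a regular sequence.

Consider first a partial system $y,z_1,u_1,\dots,u_s$. We have $S[z_1/y]/(y)\cong (S/(y,z_1))[U_1]$. Hence a localization of $S[z_1/y]$ at a prime over $\m_S$ is regular and has $y,u_1,\dots,u_s$ as a partial system. If $z_1/y$ is a nonunit there, it may be added to this partial system.

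Now write $\varepsilon$ as a unit times $y_{i_1}\cdots y_{i_l}$. Divide $z_1$ by these $l$ factors in turn, then do the same for $z_2$, and so on. After each division, localize at the contraction of $Q$. Every quotient of $z_j$ before the last is a multiple of $y_{i_l}$ in $S[z/\varepsilon]$, so it lies in $Q$. By the preceding paragraph, each division is therefore an elementary transform. The final ring is $S[z/\varepsilon]_Q$.
\end{proof}

\begin{lemma}\label{straighten}
Let $z$ be a nonempty partial system of a regular local ring $S$. Let $x\in S$ be such that its image in $S/(z)$ is a monomial, and let $j\ge1$. There is an element $\varepsilon\notin(z)$ such that, with $z'=z/\varepsilon$, the ring $S'=S[z']_{(\m_S,z')}$ has the following properties.
\begin{itemize}
\item[{\rm(1)}] $S'$ is obtained from $S$ by finitely many elementary transforms.
\item[{\rm(2)}] $z'$ is a partial system of $S'$, and $S'/(z')=S/(z)$.
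\item[{\rm(3)}] $x$ is a monomial in $S'$ transversal to $z'$, and $(z)S'\subseteq x^jS'$.
\item[{\rm(4)}] $S'[1/x]$ is a localization of $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x=u\mu+\sum c_iz_i$, where $u$ is a unit and $\mu$ is a monomial of $S$ transversal to $z$. Set $\varepsilon=\mu^{j+1}$. Lemma~\ref{dilate} gives (1) and (2). It also shows that replacing $z$ by $z'$ turns a regular system of parameters of $S$ into one of $S'$. In $S'$ we have $x=\mu\,(u+\mu^j\sum c_iz_i')$, so $x$ and $\mu$ are associates. This gives (3). Moreover $S'[1/x]=S'[1/\varepsilon]$ is a localization of $S[1/\varepsilon]$, which gives (4).
\end{proof}

\begin{lemma}\label{congruent}
Let $A$ and $A'$ be regular local rings, let $x\in\m_A$, and let $x'$ be a monomial of $A'$. Suppose that for some $l\ge2$ there is an isomorphism $A/x^lA\cong A'/x'^{\,l}A'$ taking $x$ to a unit multiple of $x'$. Then $x$ is a monomial in $A$.
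\end{lemma}

\begin{proof}
The isomorphism identifies $\m_A/\m_A^2$ with $\m_{A'}/\m_{A'}^2$, so partial systems of $A'$ lift to partial systems of $A$. Thus $x=\mu+x^lc$ with $\mu$ a monomial of $A$. The element $1-x^{l-1}c$ is a unit, so $x$ is an associate of $\mu$.
\end{proof}

The next lemma is what allows us to fix the number of variables in advance.

\begin{lemma}\label{generators}
Let $A$ be a local ring essentially of finite type over a Noetherian ring $B$. If $\Omega_{A/B}$ is generated by $n-1$ elements, then $A$ is a localization of a subalgebra $B[a_1,\dots,a_n]$.
\end{lemma}

\begin{proof}
By Nakayama's lemma we may choose generators of the form $da_1,\dots,da_{n-1}$. Then $A$ is a localization of an unramified algebra over $B[a_1,\dots,a_{n-1}]$. An unramified algebra is locally a quotient of a standard \'etale algebra \cite[18.4.7]{EGA}, so up to localization one more generator suffices.
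\end{proof}

\section{Regular local rings adapted to an algebraic point}

\begin{setting}\label{setting}
The following notation is in force in Sections 3 through 5.
\begin{itemize}
\item[(1)] $(R,\m,k)$ is a quasi-excellent local domain of dimension $d\ge1$ with quotient field $F$, and $k$ has finite $p$-degree $\rho$.
\item[(2)] $V$ is a valuation ring birationally dominating $R$, with valuation $v$ and value group $\Gamma$.
\item[(3)] $\tau$ is an indeterminate, $B=R[\tau]_{(\m,\tau)}$ and $L=F(\tau)$. We extend $v$ to $L$ by
$$v\Big(\sum c_i\tau^i\Big)=\min_i\,(v(c_i),i)\in\Gamma\oplus\mathbb Z,$$
where the order is lexicographic.
\item[(4)] $K$ is an algebraic closure of $L$. We extend $v$ further to $K$, with valuation ring $W$ and value group $\Delta=(\Gamma\oplus\mathbb Z)\otimes\mathbb Q$. Thus $W$ dominates $B$.
\item[(5)] $x$ is a nonzero element of $R$ lying in the height $1$ prime of $V$.
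\item[(6)] $n=d+\rho+2$, and $t=(t_1,\dots,t_n)$ is a list of indeterminates over $K$.
\end{itemize}
\end{setting}

The rational rank of $\Gamma$ is at most $d$ \cite[Theorem 1]{Abh}. Hence $V$ has a height $1$ prime and $\Delta$ is countable. The multiples of $v(x)$ are cofinal in $\Delta$. We give $K$ the topology in which the ideals $x^jW$ form a basis of neighborhoods of $0$. This is the topology of the absolute value defined by the rank $1$ overring of $W$.

We use two theorems from the literature. The first is Gabber's.

\begin{theorem}[{\cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO}}]\label{gabber}
Let $X$ be a quasi-excellent Noetherian scheme and $Z$ a nowhere dense closed subset. There is a finite covering $\{X_i\to X\}$ for the alteration topology such that each $X_i$ is regular and connected, and the preimage of $Z$ in $X_i$ is the support of a strict normal crossings divisor.
\end{theorem}

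\begin{corollary}\label{tower}
Every finite subset of $W$ is contained in a regular local ring $A$ dominated by $W$ such that $x$ is a monomial in $A$ and $A$ is a localization of $B[a_1,\dots,a_n]$ for some $a_i\in W$.
\end{corollary}

\begin{proof}
Let $C$ be the $B$-algebra generated by the subset. Apply Theorem~\ref{gabber} to $X=\Spec C$ and $Z=V(x)$. The $X_i$ are of finite type and generically finite over $X$, and the covering is refined by a Zariski covering of an alteration of $X$ \cite[Expos\'e II, Section 3]{ILO}. Since $K$ is algebraically closed, the valuative criterion lifts $\Spec W\to X$ to some $X_i$. Let $A\subseteq W$ be the local ring of $X_i$ at the center of $W$, and let $\kappa$ be its residue field. Then $A$ is regular, $C\subseteq A$, and $x$ is a monomial in $A$.

The dimension inequality \cite[Theorem 15.5]{Mat} gives $\dim A+\trdeg_k\kappa\le d+1$. Also $\dim_\kappa\Omega_{\kappa/k}\le\trdeg_k\kappa+\rho$. Indeed, in characteristic $p$ the right side is the $p$-degree of the finitely generated extension $\kappa$. The exact sequence
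$$\m_A/\m_A^2\longrightarrow\Omega_{A/B}\otimes\kappa\longrightarrow\Omega_{\kappa/k}\longrightarrow0$$
now shows that $\Omega_{A/B}$ is generated by $d+1+\rho=n-1$ elements. Lemma~\ref{generators} applies.
\end{proof}

The second theorem is due to Moret-Bailly \cite[Th\'eor\`eme 1.1]{MB}. It says that a universally open morphism of schemes of finite type over an algebraically closed field with a nontrivial absolute value is open on rational points. We need the following form of continuity of roots.

\begin{lemma}\label{roots}
Let $h_1,\dots,h_s\in K(Y_1,\dots,Y_s,\lambda)$ be regular at $(c,0)$, and suppose that $c$ is an isolated zero of the system $h(Y,0)=0$. Given a neighborhood of $c$ in $K^s$, the system $h(Y,x^l)=0$ has a solution in that neighborhood for all $l\gg0$.
\end{lemma}

\begin{proof}
The $h_i(Y,0)$ form a regular sequence at $c$. Hence, near $(c,0)$, the zero scheme of $h$ is flat over the $\lambda$-line. A flat morphism of finite type is universally open, and $x^l\to0$. The claim follows from Moret-Bailly's theorem.
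\end{proof}

For $b\in K^n$, let $O_b$ be the localization of $L[t]$ at the maximal ideal of polynomials that vanish at $b$. Each $g\in O_b$ has a value $g(b)\in K$. If $B[t]\subseteq S\subseteq O_b$, then the localization of $S$ at the kernel of evaluation is $O_b$. In particular,
\begin{equation}\label{height}
\text{the kernel of evaluation at $b$ is a prime of $S$ of height $n$.}
\end{equation}

\begin{definition}\label{adapted}
Let $S$ be a regular local ring, essentially of finite type over $B$, with $B[t]\subseteq S\subseteq O_b$. The pair $(S,b)$ is {\it adapted} if the following hold.
\begin{itemize}
\item[(1)] Evaluation at $b$ is a local homomorphism $S\to W$.
\item[(2)] Its kernel is generated by a partial system $z=(z_1,\dots,z_n)$.
\item[(3)] $S\otimes_BL$ is a localization of $L[t]$.
\item[(4)] $x$ is a monomial in $S$ transversal to $z$.
\end{itemize}
\end{definition}

\begin{remark}\label{almost}
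Suppose that $(S,b)$ satisfies (1)--(3) and that $x$ is a monomial in $S/(z)$. Let $S'$ be as in Lemma~\ref{straighten}. Then $(S',b)$ is adapted. Indeed, $\varepsilon(b)\neq0$, so $S'\subseteq O_b$ and $z'(b)=0$. The four conditions follow from parts (2)--(4) of that lemma.
\end{remark}

\begin{proposition}\label{start}
There is an adapted pair $(S,b)$. If $R$ is regular, we may take $S$ to be obtained by elementary transforms from a localization of $R[\tau,t]$ at a prime lying over $\m$.
\end{proposition}

\begin{proof}
By Corollary~\ref{tower}, there is $b\in W^n$ such that the localization $A$ of $B[b]$ at the center of $W$ is regular and has $x$ as a monomial. By Remark~\ref{almost}, it suffices to find a regular local ring satisfying (1)--(3) of Definition~\ref{adapted} whose image under evaluation at $b$ is $A$.

If $R$ is regular, we localize $B[t]$ at the preimage of $\m_W$. This is a regular local ring that maps onto $A$. Since $A$ is regular, the kernel is generated by a partial system, which has length $n$ by \eqref{height}.

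In general, let $I$ be the kernel of $B[t]\to B[b]$. The maximal ideal $IL[t]$ of $L[t]$ is generated by $n$ elements $f_1,\dots,f_n\in I$. Choose $0\ne h\in B$ with $hI\subseteq(f)B[t]$. Set $z=f/h^2$ and $C=B[t][z]\subseteq L[t]$. Then $I\subseteq(z)C$, so $C/(z)=B[b]$. Localize $C$ at the preimage of $\m_W$. The maximal ideal of this localization is generated by $n+\dim A$ elements, and by \eqref{height} its dimension is at least $n+\dim A$. It is therefore regular, with $z$ as a partial system. Conditions (1) and (3) are clear.
\end{proof}

\section{Moving the algebraic point}

We now alter an adapted pair in two ways, each of which moves the point arbitrarily little. The first makes a given ideal principal.

\begin{proposition}\label{step}
Let $(S,b)$ be adapted, let $J$ be an ideal of $S$ containing a power of $x$, and let $M\ge1$. There is an adapted pair $(S',b')$ such that
\begin{itemize}
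\item[{\rm(1)}] $S'$ is obtained from $S$ by a nonempty finite sequence of elementary transforms;
\item[{\rm(2)}] $JS'$ is principal;
\item[{\rm(3)}] $g(b')\equiv g(b)\pmod{x^MW}$ for every $g\in S$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $z$ be as in Definition~\ref{adapted}, and identify $A=S/(z)$ with a subring of $W$. Say $x^j\in J$. Choose generators $g_1,\dots,g_s$ of $J$ with $v(g_1(b))$ minimal, so that $g_1(b)\ne0$. By Corollary~\ref{tower}, there is a regular local ring $A'$ dominated by $W$ that contains $A$ and all the $g_i(b)/g_1(b)$. Moreover $x$ is a monomial in $A'$, and $A'$ is a localization of $B[a]$ for some $a\in W^n$. We have $JA'=g_1A'$.

Map $S[U]$ to $A'$ by evaluation at $(b,a)$. Let $\q$ be the preimage of $\m_{A'}$, and set $D=S[U]_\q$. Then $D\to A'$ is a surjection of regular local rings. Let $\p$ be its kernel. The ring $D_\p$ is the local ring of $L[t,U]$ at the maximal ideal of $(b,a)$, so $\p$ has height $2n$. The ring $D/(z)$ is a localization of $A[U]$ and hence is regular. It follows that $\p$ is generated by a partial system
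$$z_1,\dots,z_n,\ P_1,\dots,P_n,\qquad P_i\in S[U].$$
Regarded as rational functions of $(t,U)$, these $2n$ elements have $(b,a)$ as an isolated zero. By Lemma~\ref{roots}, for $l\gg0$ the system
\begin{equation}\label{system}
z_i(t)=x^lU_i,\qquad P_i(t,U)=0\qquad(1\le i\le n)
\end{equation}
has a solution $(b',a')$ as close to $(b,a)$ as we please.

Write $S$ as a localization of a finitely generated $B$-algebra $C$. Fix $l>\max(j,1)$ and a solution so close that $a'\equiv a\pmod{xW}$ and that each of the finitely many generators $g$ of $C$ is regular at $b'$ with $g(b')\equiv g(b)\pmod{x^MW}$. This congruence then holds on all of $C$. The elements of $C$ that are inverted in $S$ therefore take unit values at $b'$. Thus $S\subseteq O_{b'}$, and (3) holds.

Set $w=z/x^l$. Then $S[w]\subseteq O_{b'}$, and $w(b')=a'$ by \eqref{system}. Let $S_1$ be the localization of $S[w]$ at the preimage of $\m_W$ under evaluation at $b'$. Evaluation at $(b',a')$ and evaluation at $(b,a)$ agree on $S[U]$ modulo $\m_W$. Hence Lemma~\ref{dilate} shows that $S_1$ is obtained from $S$ by elementary transforms and that
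$$S_1=D/(z-x^lU).$$
Since $x^l\in\m_D^2$, the list $z-x^lU,\,P$ is a partial system of $D$. So the images $z_i'$ of the $P_i$ form a partial system of $S_1$. They vanish at $b'$ by \eqref{system}, and they generate a prime of height $n$. By \eqref{height}, they generate the kernel of evaluation at $b'$. Furthermore,
\begin{equation}\label{mod}
S_1/(z',x^l)=D/(z,P,x^l)=A'/x^lA'
\end{equation}
as $S$-algebras. By Lemma~\ref{congruent}, $x$ is a monomial in $S_1/(z')$. Finally, $S_1\otimes_BL$ is a localization of $S\otimes_BL$, because $x$ is a unit in $L$.

By Remark~\ref{almost}, further elementary transforms give an adapted pair $(S',b')$ with $(z')S'\subseteq x^lS'$. Equation \eqref{mod} shows that $J\subseteq(g_1,z',x^l)S_1$. As $x^l\in xJ$, we obtain
$$JS'\subseteq g_1S'+x^lS'\subseteq g_1S'+xJS'.$$
Nakayama's lemma gives $JS'=g_1S'$.
\end{proof}

The second alteration moves the point away from all hypersurfaces of bounded degree at once. This is the only purpose of the variable $\tau$. Call a polynomial in $V[\tau,t]$ {\it primitive} if one of its coefficients is a unit of $V$.

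\begin{proposition}\label{translate}
Let $(S,b)$ be adapted, and let $e,M\ge1$. There are $b'\in W^n$ and $\delta\in\Delta$ such that
\begin{itemize}
\item[{\rm(1)}] $(S,b')$ is adapted, and $g(b')\equiv g(b)\pmod{x^MW}$ for every $g\in S$;
\item[{\rm(2)}] $v(g(b'))\le\delta$ for every primitive $g\in V[\tau,t]$ of total degree at most $e$.
\end{itemize}
\end{proposition}

\begin{proof}
By Definition~\ref{adapted}(3), $S$ is a localization of a ring $C=B[t][g_1/h,\dots,g_s/h]$, where $g_i,h\in B[t]$ and $h$ is a unit of $S\otimes_BL$. Choose $0\neq r\in B$ with $r/h\in S$. For a positive integer $q$, to be chosen below, set
$$\eta_i=r\,x^M\tau^{q^i},\qquad b'=b+\eta .$$

(1) Let $\theta$ be the $L$-automorphism $t\mapsto t+\eta$ of $L(t)$. For $g\in B[t]$ we have $\theta(g)-g\in rx^MB[t]\subseteq hx^MS$. In particular $\theta(h)\in h(1+x^MS)$, and so $\theta(g_i/h)\equiv g_i/h\pmod{x^MS}$. Thus $\theta$ maps $C$ into $S$ and is congruent to the identity modulo $x^MS$. It follows that $\theta(S)\subseteq S$ and that the congruence holds on $S$. The same argument applies to $\theta^{-1}$, so $\theta$ is a $B$-automorphism of $S$. Since $g(b')=\theta(g)(b)$, statement (1) follows.

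(2) Let $\pi:\Delta\to\mathbb Q$ be the projection onto the second summand. It vanishes on $v(F^\times)$. Let $E$ be the $F$-span of the elements $\tau^ib^\beta$ with $i+|\beta|\le e$. Nonzero elements of $K$ on which $\pi\circ v$ takes distinct values are linearly independent over $F$. Hence $\pi(v(E\setminus0))$ is a finite set, say of diameter $c$.

Choose $q>e+c+e\,|\pi(v(r))|$. For a multi-index $\alpha$ we have
$$\pi(v(\eta^\alpha))=|\alpha|\,\pi(v(r))+\sum_i\alpha_iq^i .$$
For distinct $\alpha$ with $|\alpha|\le e$, the sums on the right are distinct multiples of $q$. So the numbers $\pi(v(\eta^\alpha))$ differ from one another by more than $c$.

Let $g$ be primitive of degree at most $e$, and write $g(b+t)=\sum_\alpha g_\alpha t^\alpha$. Each $g_\alpha$ lies in $E$. By the choice of $q$, the nonzero terms of $g(b')=\sum g_\alpha\eta^\alpha$ have distinct values. Therefore
$$v(g(b'))\le\min_\alpha v(g_\alpha)+e\max_iv(\eta_i).$$
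As $b\in W^n$, the $g_\alpha$ generate the same ideal of $W$ as the coefficients of $g$ viewed as a polynomial in $t$. One of these coefficients is a primitive polynomial in $\tau$ of degree at most $e$, so its value is at most $e\,v(\tau)$. We may take $\delta=e\,v(\tau)+e\max_iv(\eta_i)$.
\end{proof}

\section{Valuation rings as monoidal Shannon extensions}

\begin{theorem}\label{main}
Let $R$ be a quasi-excellent local domain of dimension $d\ge1$ with quotient field $F$, whose residue field has finite $p$-degree $\rho$. Let $V$ be a valuation ring birationally dominating $R$, and set $N=d+\rho+3$. There are a valuation ring $V^*$ of the rational function field $F(t_1,\dots,t_N)$ and regular local rings $R_0\subset R_1\subset\cdots$, essentially of finite type over $R$, such that the following hold.
\begin{itemize}
\item[{\rm(1)}] $V^*\cap F=V$.
\item[{\rm(2)}] Each $R_{i+1}$ is a local monoidal transform of $R_i$ with center of height $2$, and $V^*=\bigcup_iR_i$.
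\item[{\rm(3)}] Every nonzero nonunit of $V^*$ is a monomial in infinitely many of the $R_i$.
\item[{\rm(4)}] If $R$ is regular, then $R_0$ is a localization of $R[t_1,\dots,t_N]$ at a prime lying over the maximal ideal of $R$.
\end{itemize}
\end{theorem}

\begin{proof}
We use Setting~\ref{setting}, with $t_N=\tau$. Let $\gamma_0,\gamma_1,\dots$ be a list of the nonnegative elements of $\Delta$. We construct adapted pairs $(S_m,b_m)$ and positive integers $M_0\le M_1\le\cdots$ with $M_mv(x)>\gamma_m$. Proposition~\ref{start} provides $(S_0,b_0)$, and we choose any suitable $M_0$.

Given $(S_m,b_m)$ and $M_m$, set
$$J_m=\{g\in B[t]\mid v(g(b_m))\ge\gamma_m\}.$$
This is an ideal containing $x^{M_m}$. Apply Proposition~\ref{step} to $J_mS_m$ with $M=M_m$. To the resulting pair apply Proposition~\ref{translate} with $e=m+1$ and $M=M_m$. We obtain an adapted pair $(S_{m+1},b_{m+1})$ such that $J_mS_{m+1}$ is principal, and a bound $\delta_{m+1}$. Choose $M_{m+1}\ge M_m$ with $M_{m+1}v(x)>\max(\gamma_{m+1},\delta_{m+1})$. By construction,
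\begin{equation}\label{cauchy}
g(b_l)\equiv g(b_m)\pmod{x^{M_m}W}\qquad\text{for all }g\in S_m\text{ and }l\ge m.
\end{equation}

Let $g\in V[\tau,t]$ be primitive, and let $m\ge\max(1,\deg g)$. Then $v(g(b_m))\le\delta_m<M_mv(x)$. By \eqref{cauchy}, the coordinates of $b_l$ and $b_m$ are congruent modulo $x^{M_m}W$ for $l\ge m$. Hence $v(g(b_l))=v(g(b_m))$ for all $l\ge m$. Every nonzero element of $L(t)$ is an element of $F^\times$ times a quotient of primitive polynomials. Therefore
$$v^*(g)=v(g(b_l))\qquad(l\gg0)$$
defines a valuation on $L(t)$ that extends $v|_F$. Its valuation ring $V^*$ satisfies (1). By Definition~\ref{adapted}(1), $V^*$ dominates every $S_m$. By \eqref{cauchy} and the inequality $M_mv(x)>\gamma_m$, we also have
$$J_m=\{g\in B[t]\mid v^*(g)\ge\gamma_m\}.$$

We claim that $V^*=\bigcup_mS_m$. Let $f/g\in V^*$, where $f,g\in B[t]$ and $g\ne0$. Then $v^*(g)=\gamma_m$ for some $m$, and both $f$ and $g$ lie in $J_m$. Write $J_mS_{m+1}=cS_{m+1}$, so that $v^*(c)\ge\gamma_m$. The element $g/c$ of $S_{m+1}$ has value at most $0$, and hence it is a unit of $S_{m+1}$. Thus $f/g=(f/c)(g/c)^{-1}\in S_{m+1}$, which proves the claim.

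Let $\{R_i\}$ be the sequence obtained by inserting the elementary transforms between consecutive rings $S_m$. If $R$ is regular, we also place in front the transforms given by Proposition~\ref{start}. This proves (2) and (4).

A nonzero nonunit of $V^*$ divides a power of $x$ in $V^*$, and hence in $S_m$ for all $m\gg0$. Since $x$ is a monomial in $S_m$, statement (3) follows.
\end{proof}

\begin{corollary}
Let $R$ be an excellent regular local ring of dimension $d\ge1$ with perfect residue field and quotient field $F$. Every valuation ring birationally dominating $R$ has the form $S\cap F$, where $S$ is a valuation ring and a monoidal Shannon extension of a localization of $R[t_1,\dots,t_{d+3}]$.
\end{corollary}

\begin{remark}
Quadratic transforms cannot replace monoidal ones in Theorem~\ref{main}, however large $N$ is. A quadratic Shannon extension that is a valuation ring has rank at most $2$ \cite[Theorem 8.1]{HLOST}, while the rank of $V^*$ is at least that of $V$.
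\end{remark}

\section{The completion of a monoidal Shannon extension}

We first record a form of the decomposition of \cite[Theorem 5.4]{HLOST} that holds for monoidal transforms. As in that article, the valuation rings are limits of divisorial ones.

\begin{proposition}\label{decompose}
Let $S=\bigcup_iR_i$ be a monoidal Shannon extension. Suppose that for infinitely many $i$ the element $x$ is a monomial of $R_i$ with at most $r$ distinct prime factors. Then $S=S[1/x]\cap V_1\cap\dots\cap V_r$ for some valuation overrings $V_j$ of $S$.
\end{proposition}

\begin{proof}
For each such $i$, let $V_{i1},\dots,V_{ir}$ be the localizations of $R_i$ at the prime factors of $x$, with repetitions if necessary. Then $R_i=R_i[1/x]\cap\bigcap_jV_{ij}$. Fix a nonprincipal ultrafilter on the set of these indices. Let $V_j$ consist of the elements that lie in $V_{ij}$ for a set of indices $i$ in the ultrafilter. Then $V_j$ is a valuation ring containing $S$. An element of $S[1/x]\cap\bigcap_jV_j$ lies in $R_i[1/x]\cap\bigcap_jV_{ij}$ for some $i$, and so it lies in $S$.
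\end{proof}

For the rest of the article $k$ is a perfect field. A {\it germ} is the local ring of a closed point on a scheme of finite type over $k$. It is {\it smooth} if it is regular. Maps between germs are local $k$-homomorphisms, and they need not be injective. If $A$ is a germ with residue field $\kappa$, then $\Omega_{A/k}\otimes\kappa\cong\m_A/\m_A^2$. So by Lemma~\ref{generators}, a germ of embedding dimension at most $s$ is a localization of a $k$-algebra with $s+1$ generators.

\begin{theorem}\label{completion}
Let $A$ be the direct limit of a sequence $A_1\to A_2\to\cdots$ of smooth germs of dimension at most $s$. Let $x\in A_1$ be an element whose image in every $A_m$ is a monomial. Let $R$ be the localization of the polynomial ring $k[x,X_1,\dots,X_{2s}]$ at the origin. There is a monoidal Shannon extension $S=\bigcup_iR_i$ of $R$, with each $R_i$ a germ, such that the following hold.
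\begin{itemize}
\item[{\rm(1)}] The $x$-adic completions of $S$ and $A$ are isomorphic as $k$-algebras, by an isomorphism that preserves the ideal generated by $x$.
\item[{\rm(2)}] $x$ is a monomial in infinitely many $R_i$.
\item[{\rm(3)}] $T=S[1/x]$ is a localization of $R$, and $S=T\cap V_1\cap\dots\cap V_s$ for valuation rings $V_j$. If $x$ is a regular parameter in every $A_m$, one valuation ring suffices.
\end{itemize}
\end{theorem}

\begin{proof}
Put $A_0=k[x]_{(x)}$ at the start of the sequence, and write $\widehat A_m$ for the $x$-adic completion of $A_m$. We construct smooth germs $S_m$ of dimension $2s+1$, partial systems $z^{(m)}$ of $S_m$, and $k$-homomorphisms $\psi_m:S_m/(z^{(m)})\to\widehat A_m$ such that
\begin{itemize}
\item[(a)] $x$ is a monomial in $S_m$ transversal to $z^{(m)}$, and $S_m[1/x]$ is a localization of $R$;
\item[(b)] $\psi_m(x)$ is a unit multiple of $x$, and $\psi_m$ induces $S_m/(z^{(m)},x^j)\cong A_m/x^jA_m$ for all $j$.
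\end{itemize}
We begin with $S_0=R$ and $z^{(0)}=(X_1,\dots,X_{2s})$.

Assume that stage $m$ has been reached. Write $z=z^{(m)}$ and $l=m+2$. By (b), the length of $z$ is $2s+1-\dim A_m\ge s+1$. Hence there is a list $a$ of the same length such that $A_{m+1}$ is a localization of $k[a]$. By Lemma~\ref{dilate} and (b),
$$S_m[z/x^l]/(x^l)\cong(A_m/x^lA_m)[U].$$
Map $A_m[U]$ to $A_{m+1}$ by $U\mapsto a$, and let $D$ be the localization of $A_m[U]$ at the preimage of the maximal ideal. Let $S'$ be the corresponding localization of $S_m[z/x^l]$. It is a smooth germ obtained from $S_m$ by elementary transforms, and $S'/x^lS'\cong D/x^lD$. Since $l\ge2$, this isomorphism identifies the cotangent spaces of $S'$ and $D$.

The kernel of the surjection $D\to A_{m+1}$ is generated by a partial system. Lift it, modulo $x^l$, to a partial system $z'$ of $S'$. Then $G=S'/(z')$ is a smooth germ, and there is an isomorphism
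\begin{equation}\label{G}
G/x^lG\cong A_{m+1}/x^lA_{m+1}
\end{equation}
taking $x$ to a unit multiple of $x$. By Lemma~\ref{congruent}, $x$ is a monomial in $G$. Also $\dim G=\dim A_{m+1}\le s$, so $z'$ is not empty.

As $k$ is perfect, $G$ is formally smooth over $k$. Thus \eqref{G} lifts to a $k$-homomorphism $\psi_{m+1}:G\to\widehat A_{m+1}$. Since $l\ge2$, it takes $x$ to a unit multiple of $x$. It is an isomorphism modulo $x$, and $x$ is a nonzerodivisor in both rings. Hence it is an isomorphism modulo every power of $x$.

Applying Lemma~\ref{straighten} to $S'$ and $z'$ gives $S_{m+1}$ and $z^{(m+1)}$ with $S_{m+1}/(z^{(m+1)})=G$. Conditions (a) and (b) hold at stage $m+1$. In addition,
\begin{itemize}
\item[(c)] $z^{(m)}\subseteq x^{m+2}S_{m+1}$, and the two maps $S_m\to A_{m+1}/x^{m+2}A_{m+1}$ induced by $\psi_m$ and by $\psi_{m+1}$ coincide.
\end{itemize}

Let $S=\bigcup_mS_m$, and fix $j$. By (b) and (c), the surjections $S_m\to A_m/x^jA_m$ for $m\ge j$ are compatible. They define a surjection $S\to A/x^jA$ whose kernel contains $x^j$. An element of the kernel already maps to $0$ in $A_m/x^jA_m$ for some $m\ge j$. By (b) and (c), it lies in $(z^{(m)},x^j)S_m\subseteq x^jS$. Thus $S/x^jS\cong A/x^jA$. These isomorphisms are compatible as $j$ varies, which proves (1).

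Statement (2) and the assertion about $T$ follow from (a). By (a) and (b), $x$ has at most $\dim A_m\le s$ prime factors in $S_m$. If $x$ is a regular parameter of $A_m$, then it is a regular parameter of $S_m$. Proposition~\ref{decompose} completes the proof of (3).
\end{proof}

Conversely, a monoidal Shannon extension whose rings are germs and that satisfies (2) is itself a direct limit of the kind considered in Theorem~\ref{completion}. So, as the dimension varies, the theorem gives the complete list of the $x$-adic completions of these extensions.

\begin{corollary}\label{images}
Let $D$ be a local $k$-algebra.
\begin{itemize}
\item[{\rm(1)}] Suppose that $D$ is the direct limit of a sequence of smooth germs of dimension at most $s$. Then $D\cong S/xS$ for a monoidal Shannon extension $S$ of a localized polynomial ring in $2s+3$ variables. Moreover $S=T\cap V$, where $T=S[1/x]$ is a regular Noetherian UFD and $V$ is a valuation ring.
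\item[{\rm(2)}] $D$ is a homomorphic image of a monoidal Shannon extension whose rings are germs if and only if $D$ is the direct limit of a sequence of germs of bounded embedding dimension.
\end{itemize}
\end{corollary}

\begin{proof}
(1) Write $D=\varinjlim D_m$, and apply Theorem~\ref{completion} to the rings $A_m=D_m[x]_{(\m_{D_m},x)}$.

(2) If $D=S/I$ with $S=\bigcup_iR_i$, then $D$ is the limit of the germs $R_i/(I\cap R_i)$. Their embedding dimensions are at most $\dim R_0$.

Conversely, let $D=\varinjlim D_m$, where each germ $D_m$ has embedding dimension at most $s$. Then $D_m$ is a quotient of a localization $E_m$ of $k[Y_1,\dots,Y_{s+1}]$ at a maximal ideal. Lifting the images of the $Y_i$, we lift $D_m\to D_{m+1}$ to a local homomorphism $E_m\to E_{m+1}$. Hence $D$ is a homomorphic image of $\varinjlim E_m$, to which (1) applies.
\end{proof}

\section{Examples}

If $S$ is a quadratic Shannon extension, then its maximal ideal is principal or idempotent, and $\Spec S$ is a Noetherian space \cite[Proposition 3.5 and Theorem 4.1]{HLOST}. Example~\ref{wild} shows that both properties can fail for a monoidal Shannon extension, even when it has the form $T\cap V$.

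\begin{example}\label{wild}
Assume that $k$ has characteristic different from $2$. Let $D_m$ be the localization of $k[y_1^{1/2^m},y_2^{1/2^m}]$ at the origin, and set $D=\bigcup_mD_m$. Corollary~\ref{images} gives a monoidal Shannon extension $S=T\cap V$ of a $7$-dimensional regular local ring with $S/xS\cong D$.

For $1\le j\le m$, the elements $y_1^{1/2^j}+y_2^{1/2^j}$ are pairwise coprime divisors of $y_1-y_2$ in $D_m$. Since $D$ is integral over each $D_m$, the element $y_1-y_2$ has infinitely many minimal primes in $D$. Hence $\Spec S$ is not Noetherian.

The element $x$ is a regular parameter in infinitely many rings of the sequence, so $x\notin\m_S^2$. Thus $\m_S$ is not idempotent. If $\m_S$ were principal, it would be generated by $x$, and $D$ would be a field. So $\m_S$ is not principal either.
\end{example}

\begin{example}
Assume that $k$ has characteristic $p>0$. Let $A_m$ be the localization at the origin of $k[y_1^{1/p^m},\dots,y_s^{1/p^m}]$, and let $x=y_1$. Then $A$ is a perfect ring, and so is its $x$-adic completion. By Theorem~\ref{completion}, this perfect ring is the completion of a monoidal Shannon extension whose quotient field is a rational function field in $2s+1$ variables over $k$.
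\end{example}

\end{document}
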